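\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}

\begin{document}
\title{Parallel forms, harmonic functions and bi-Lipschitz embedding into Euclidean space for non-negatively curved graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{Abstract}\end{center}

We prove that a graph of bounded degree satisfying the Bakry--\'Emery condition $CD(\infty,0)$ is bi-Lipschitz equivalent to a subset of a lattice $\Z^N$. Both $N$ and the distortion depend only on the degree bound. The graph may be finite or infinite, and the Laplacian may be the standard or the normalized one. Volume doubling, the Poincar\'e inequality and Gaussian heat kernel estimates do not suffice for such an embedding. The proof rests on an $\eps$-regularity theorem: a harmonic function whose gradient has almost constant length is uniformly close, in gradient, to an exactly parallel form. As a second application, we show that the growth rates of harmonic functions have a uniform gap just above linear growth.

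\section{Introduction}

A manifold of non-negative Ricci curvature resembles Euclidean space in many ways, and one would like to know how far the resemblance goes for graphs. Bauer, Horn, Lin, Lippner, Mangoubi and Yau \cite{BHLLMY15} proved a Li--Yau inequality under an exponential form of the curvature dimension inequality. Horn, Lin, Liu and Yau \cite{HLLY19} showed that the variant $CDE'(n,0)$ yields volume doubling, the Poincar\'e inequality, Gaussian heat kernel estimates, and finite dimensionality of the spaces of harmonic functions of polynomial growth.

The hypothesis has since been weakened to the classical condition of Bakry and \'Emery \cite{BE85}. After work of M\"unch \cite{M19} under $CD(n,0)$ and of Blachar, Pajot and Salez \cite{BPS26} on edge-regular graphs, Guo, Huang and Huang \cite{GHH26} proved volume doubling and the Poincar\'e inequality for all graphs of bounded degree satisfying $CD(\infty,0)$. This settled a conjecture of Cushing, Liu and Peyerimhoff \cite{CLP20}. Ding, Liu and Zhou \cite{DLZ26} extended the result to weighted graphs, and obtained a Li--Yau inequality and the sharp exponent of volume growth.

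Doubling, Poincar\'e and Gaussian estimates also hold on graphs whose geometry is far from Euclidean. The standard example is the Cayley graph of the discrete Heisenberg group, which has no bi-Lipschitz embedding into any $\R^N$; see \cite{S96}. Doubling does give an embedding of every power $d^\theta$, $\theta<1$, of the metric \cite{A83}. For the metric itself it gives Euclidean distortion $O(\sqrt{\log |V|})$ on a finite graph \cite{GKL03}, and Heisenberg balls show that this cannot be improved \cite{LN14}. So these estimates leave open whether non-negative curvature makes a graph Euclidean in the metric sense.

We show that it does. \emph{Every non-negatively curved graph of bounded degree is bi-Lipschitz equivalent to a subset of $\Z^N$, with $N$ and the distortion controlled by the degree alone.} Since $\Z^N$ is itself non-negatively curved, this determines the subsets of such graphs up to bi-Lipschitz equivalence. The closest earlier results that we know are the embeddings of flat tori by Haviv and Regev \cite{HR13}, and of flat orbifolds and spaces of bounded curvature and diameter by Eriksson-Bique \cite{EB18}. Our graphs need not be locally homogeneous, and they can have conical points, as on the surface of a large cube. We know of no analogous theorem for general manifolds of non-negative Ricci curvature.

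The reason for the result is a rigidity that manifolds lack. If a harmonic function on a large ball has a gradient of almost constant length, then its gradient is uniformly close to an \emph{exactly} parallel form. Consequently, at every point and scale, the gradient of a smooth function consists of a parallel part and a part that decays at a definite power rate towards smaller scales. The decaying parts can be summed over all scales. The parallel parts cannot, so we remove them with the unitary groups generated by the parallel forms, and account for them at a single scale.

Several ingredients have precedents. Harmonic functions with almost constant gradient are the splitting functions of Cheeger and Colding \cite{CC96}, and sorting points by their number of splitting directions follows Cheeger and Naber \cite{CN13}. On graphs, harmonic functions with constant gradient length were used in \cite{DLZ26} to bound volume growth. Spectral multipliers of finite propagation go back to \cite{CGT82}. The final summation uses Assouad's coloring argument \cite{A83}, together with Whitney decompositions as in \cite{Se11,EB18}.

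Section \ref{sec:statement} fixes the notation and states the results. Section \ref{sec:parallel} collects heat kernel estimates and introduces parallel forms. The $\eps$-regularity theorem is proved in Section \ref{sec:reg}, and the decay of gradients in Section \ref{sec:decay}. The embedding is constructed in Section \ref{sec:embed}.

\section{Preliminaries and statement of main results}\label{sec:statement}

Let $G=(V,E)$ be a connected, locally finite graph, with symmetric edge weights $\omega_{xy}>0$ and a vertex measure $\mu>0$. Loops do not affect the Laplacian and are ignored. We write $d(x,y)$ for the graph distance, $B(x,r)$ for the closed ball, $V(x,r)$ for its measure, and $\avg_B$ for the $\mu$-average over $B$. A number is \emph{dyadic} if it is a power of $2$. Sums over scales always run over dyadic numbers.

\subsection{Laplace operators on graphs}

Put $q(x,y)=\omega_{xy}/\mu(x)$ and
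\[
\Delta u(x)=\sum_{y\sim x}q(x,y)(u(y)-u(x)),\qquad \langle f,g\rangle=\sum_x\mu(x)f(x)g(x).
\]
The norm of $\ell^2=\ell^2(V,\mu)$ is $\|\cdot\|$, and $\delta_x=\one_{\{x\}}/\mu(x)$. A \emph{form} is an antisymmetric function on oriented edges, such as $\nabla u(x,y)=u(y)-u(x)$. For forms $\alpha,\beta$ set
\[
\Gamma(\alpha,\beta)(x)=\frac12\sum_{y\sim x}q(x,y)\alpha(x,y)\beta(x,y),\qquad |\alpha|=\Gamma(\alpha,\alpha)^{1/2}.
\]
Inside $\Gamma$, a function stands for its gradient, so that $\Gamma(u)=\Gamma(u,u)=|\nabla u|^2$.

\subsection{Curvature dimension inequalities}

The iterated gradient form is
\[
2\Gamma_2(f,g)=\Delta\Gamma(f,g)-\Gamma(f,\Delta g)-\Gamma(\Delta f,g).
\]
The graph satisfies $CD(\infty,0)$ if $\Gamma_2(f)=\Gamma_2(f,f)\ge0$ for all $f$. This condition follows from $CD(n,0)$, and from the condition $CDE'(n,0)$ of \cite{HLLY19}; see \cite{M17}.

\begin{definition}
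For an integer $b\geq1$, let $\G_b$ be the class of graphs satisfying $CD(\infty,0)$ for which all $\omega_{xy}$ and $\mu(x)$ are positive integers, $\sum_y\omega_{xy}\le b$ and $\mu(x)\le b$.
\end{definition}

This covers unweighted graphs of degree at most $b$, both with the standard Laplacian ($\mu\equiv1$) and with the normalized one ($\mu=\deg$). Unless we say otherwise, constants depend only on $b$, and $X\lesssim Y$ means $X\le CY$ with such a constant.

\subsection{Main results}

\begin{theorem}\label{th:main}
For every $b$ there are $N$ and $C$ such that every $G\in\G_b$ admits a map $\Theta:V\to\Z^N$ with
\[
d(x,y)\le|\Theta(x)-\Theta(y)|\le C\,d(x,y)\qquad\text{for all }x,y\in V.
\]
\end{theorem}

Our second result concerns harmonic functions of polynomial growth.

\begin{theorem}\label{th:gap}
There is $\gamma=\gamma(b)>0$ with the following property. If $G\in\G_b$, $\Delta u=0$ and $\sup_{B(o,r)}|u|=o(r^{1+\gamma})$ as $r\to\infty$, then $|\nabla u|$ is constant. In particular $u$ grows at most linearly.
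\end{theorem}

Manifolds have no such gap, as is shown by smoothed two-dimensional cones of angle slightly less than $2\pi$.

\begin{remark}
Integrality of the weights ensures that there are only finitely many balls of a given radius, up to isomorphism. The proofs use this, and we make no claim for arbitrary real weights. The constants come from compactness arguments and are not explicit.
\end{remark}

\section{The heat kernel and parallel forms}\label{sec:parallel}

From now on $G\in\G_b$. Note that $1/b\le q(x,y)$ on edges and $\sum_yq(x,y)\le b$.

\subsection{The heat kernel on graphs}

Let $P_t=e^{t\Delta}$ and $p_t(x,\cdot)=P_t\delta_x$. We take the following facts from the literature.

\begin{proposition}\label{pro:known}
There are $c>0$ and $\kappa>1$, depending only on $b$, such that:
\begin{enumerate}
\item[(a)] $V(x,2r)\lesssim V(x,r)$ for all $r>0$.
\item[(b)] For $r\ge1$ and $B=B(x,r)$,
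\[
\Big(\avg_B|g-\avg_Bg|^{2\kappa}\Big)^{1/\kappa}\lesssim r^2\avg_{B(x,2r)}\Gamma(g).
\]
\item[(c)] For $t\ge1$, $p_t(x,y)\lesssim V(x,\sqrt t)^{-1}e^{-cd(x,y)/\sqrt t}$. If also $d(x,y)\le\sqrt t$, then $p_t(x,y)\gtrsim V(x,\sqrt t)^{-1}$.
\item[(d)] Non-negative harmonic functions on $V$ are constant.
\item[(e)] $\Gamma(P_tg)\le P_t(g^2)/(2t)$ for bounded $g$ and $t>0$.
\end{enumerate}
\end{proposition}

Doubling and the Poincar\'e inequality are proved in \cite{GHH26} for the standard Laplacian, and in \cite{DLZ26} for a class of Markov kernels that contains $I+\Delta/b$. They imply (b) by \cite{HK00}, and (c) and (d) by \cite{D99}. Part (e) is the usual consequence of $CD(\infty,0)$; see \cite{LL15}.

Let $X_t$ be the Markov chain generated by $\Delta$, and let $\tau_{x,R}$ be its exit time from $B(x,R)$. By (a), (c) and the strong Markov property,
\begin{equation}\label{eq:exit}
\mathbb P_x(\tau_{x,R}\le t)\lesssim e^{-cR/\sqrt t},\qquad t\ge1.
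\end{equation}
Applying (e) to $g=p_{t/2}(y,\cdot)$ gives, with a smaller $c$,
\begin{equation}\label{eq:gradp}
|\nabla p_t(y,\cdot)|(z)\lesssim t^{-1/2}V(y,\sqrt t)^{-1}e^{-cd(y,z)/\sqrt t},\qquad t\ge2.
\end{equation}

\begin{lemma}\label{lem:osc}
If $|w|\le1$ and $|\Delta w|\le R^{-2}$ on $B(x,R)$, and $1\le r\le R$, then $\osc_{B(x,r)}w\lesssim(r/R)^{1/2}$.
\end{lemma}
\begin{proof}
We may assume $r\le R/4$. Put $t=rR$ and $\tilde w=w\one_{B(x,R)}$. For $y\in B(x,r)$, Dynkin's formula at the time $t\wedge\tau_{y,R/2}$ and \eqref{eq:exit} give
\[
|w(y)-P_t\tilde w(y)|\lesssim t/R^2+e^{-cR/\sqrt t}\lesssim (r/R)^{1/2}.
\]
By (e), the oscillation of $P_t\tilde w$ on $B(x,r)$ is $\lesssim r/\sqrt t=(r/R)^{1/2}$.
\end{proof}

\begin{lemma}\label{lem:test}
Fix $y\in V$ and write $\pi_s=\one_{B(y,s)}/V(y,s)$.
\begin{enumerate}
\item[(i)] For $R\ge1$ there is $\varphi:V\to[0,1]$, equal to $1$ on $B(y,R/4)$ and to $0$ outside $B(y,R/2)$, with $|\nabla\varphi|\lesssim R^{-1}$ and $|\Delta\varphi|\lesssim R^{-2}$.
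\item[(ii)] For dyadic $r,R$ with $2\le r\le R/4$, there is $\eta\ge0$ supported in $B(y,R/2)$ such that
\[
\eta\gtrsim\sum_{r\le s\le R/4}s^2\pi_s,\qquad \Delta\eta\le C\pi_R-c\pi_r,\qquad \frac{\eta}{R}+|\nabla\eta|\lesssim\sum_{r\le s\le R}s\,\pi_s .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For bounded $R$, take an indicator function. Otherwise let $f=P_t\one_{B(y,3R/8)}$, where $t$ is a small fixed multiple of $R^2$. By \eqref{eq:exit}, $f\ge3/4$ on $B(y,R/4)$ and $f\le1/4$ outside $B(y,R/2)$. By (e), $|\nabla f|\lesssim1/R$. Also
\[
\Delta f(x)=-\big\langle1,\Gamma\big(p_{t/2}(x,\cdot),P_{t/2}\one_{B(y,3R/8)}\big)\big\rangle=O(R^{-2})
\]
by (e) and \eqref{eq:gradp}. Compose $f$ with a fixed smooth function that rises from $0$ to $1$ on $[1/4,3/4]$.

(ii) Let $g=\int_{r^2}^{R^2}p_t(y,\cdot)\,dt$ and $\eta=\varphi g$. The first bound follows from the lower bound in (c). By (c) and \eqref{eq:gradp},
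\[
\frac{g(z)}R+|\nabla g|(z)\lesssim\sum_{r\le s\le R}\frac{s}{V(y,s)}e^{-cd(y,z)/s}.
\]
For $z\in B(y,R)$, doubling shows that the terms with $s<d(y,z)$ sum to at most $Cs_0/V(y,s_0)$, where $s_0$ is the least dyadic number with $s_0\geq d(y,z)$. This gives the third bound. It also shows that $g/R+|\nabla g|\lesssim R/V(y,R)$ when $R/8\le d(y,z)\le R$. The second bound now follows from
\[
\Delta\eta=\varphi\,\big(p_{R^2}(y,\cdot)-p_{r^2}(y,\cdot)\big)+2\Gamma(\varphi,g)+g\Delta\varphi.\qedhere
\]
\end{proof}

\subsection{Parallel forms}

To a form $\alpha$ we attach the skew-symmetric operator
\[
D_\alpha g(x)=\frac12\sum_{y\sim x}q(x,y)\alpha(x,y)g(y).
\]
Thus $D_\alpha g=\Gamma(\alpha,g)+g\,D_\alpha1$. We identify operators with matrices, and functions with multiplication operators. In this notation $2D_{\nabla f}=[\Delta,f]$.

\begin{definition}
A form $\alpha$ is \emph{parallel at} $x$ if there is a function $f$ such that $\alpha=\nabla f$ on all edges meeting $B(x,1)$, $\Delta f=0$ on $B(x,1)$, and $\Gamma_2(f)(x)=0$.
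\end{definition}

In that case $D_\alpha g=\Gamma(\alpha,g)$ on $B(x,1)$. A parallel form need not be a gradient globally.

\begin{lemma}\label{lem:commute}
If $\alpha$ and $\beta$ are parallel at $x$, then row $x$ of $[\Delta,D_\alpha]$ and row $x$ of $[D_\alpha,D_\beta]$ vanish.
\end{lemma}
\begin{proof}
These rows involve only edges meeting $B(x,1)$, so we may assume $\alpha=\nabla f$ and $\beta=\nabla g$. The quadratic form $\Gamma_2(\cdot)(x)$ is non-negative and vanishes at $f$. Hence, for every $h$,
\[
0=2\Gamma_2(f,h)(x)=[\Delta,D_\alpha]h(x).
\]
Next, by the Jacobi identity,
\[
2[D_\alpha,D_\beta]=[[D_\alpha,\Delta],g]+[\Delta,[D_\alpha,g]].
\]
Row $x$ of the first term vanishes. The matrix $[D_\alpha,g]$ has entries $\frac12q\,\nabla f\,\nabla g$, so it is unchanged when $f$ and $g$ are exchanged. Therefore $[D_\alpha,D_\beta]$ and its negative $[D_\beta,D_\alpha]$ have the same row $x$.
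\end{proof}

We need to compare the increments of a function at different vertices. Let $S_u(x)$ be the list in which $\nabla u(x,y)$ is repeated $b!\,q(x,y)$ times for each $y\sim x$, padded with zeros to length $b\cdot b!$, and sorted in increasing order. We norm lists by $|S|^2=(2\cdot b!)^{-1}\sum_iS_i^2$. Then
\[
|S_u|=|\nabla u|,\qquad |S_u-S_v|\le|\nabla(u-v)|,
\]
and the entries of $S_u$ sum to $b!\,\Delta u$. Put
\[
Q(u)=\Gamma_2(u)+(\Delta u)^2\ge0 .
\]

\begin{lemma}\label{lem:gap}
There is $L=L(b)$ such that, for all functions $u$ and all $x\sim y$,
\[
|S_u(x)-S_u(y)|^2\lesssim\sum_{z\in B(x,L)}Q(u)(z).
\]
\end{lemma}
\begin{proof}
\emph{Step 1: if $Q(f)\equiv0$, then $S_f$ is constant.} The function $\Gamma(f)$ is non-negative and harmonic, hence constant, so $\nabla f$ is bounded. Let $\Delta_0=\Delta$ and $\Delta_{j+1}=[\Delta_j,f]$, and put
\[
M_j(x)=\Delta_j1(x)=\sum_yq(x,y)(f(y)-f(x))^j,\qquad j\ge1.
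\]
Lemma \ref{lem:commute} gives $[\Delta_0,\Delta_1]=0$. Applying the derivation $[\,\cdot\,,f]$ to this $n$ times, we get
\[
\sum_{j=0}^n\binom nj[\Delta_j,\Delta_{n+1-j}]=0.
\]
Suppose that $M_1,\dots,M_n$ are constant, and apply this identity to the function $1$. The terms with $j\ge1$ vanish, leaving $\Delta M_{n+1}=0$. Being bounded, $M_{n+1}$ is constant. Since $M_1=0$, all $M_j$ are constant by induction. These power sums determine the list $S_f$.

\emph{Step 2: there is $L$ such that $Q(f)=0$ on $B(x,L)$ implies $S_f(x)=S_f(y)$ for all $y\sim x$.} Fix $(G,x)$. The functions with $Q(f)=0$ on $B(x,n)$ form a linear space $\mathcal K_n$. For each $j$, the restrictions of $\mathcal K_n$ to $B(x,j)$ decrease with $n$, and so stabilize at a space $\mathcal K^j$. The restriction map $\mathcal K^{j+1}\to\mathcal K^j$ is onto. Hence every element of $\mathcal K^2$ extends to a function with $Q\equiv0$. By Step 1, the implication holds at $(G,x)$ for some radius $n$.

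It then holds, with radius $n$, for every rooted graph having the same weighted ball of radius $n+2$. The rooted graphs of $\G_b$ form a compact space in the local topology, so a single radius $L$ serves for all of them.

\emph{Step 3.} The quadratic form $u\mapsto\sum_{B(x,L)}Q(u)$ acts on functions on $B(x,L+2)$, and it is one of finitely many such forms. It therefore dominates a constant times the squared distance from $u$ to its kernel. Compare $u$ with the nearest element of the kernel and use Step 2.
\end{proof}

\section{An $\eps$-regularity theorem}\label{sec:reg}

We measure the failure of $u$ to be harmonic on a ball by
\[
[u]_{x,R}=\sup_{B(x,R)}\big(R|\Delta u|+R^2|\nabla\Delta u|\big).
\]

\begin{theorem}\label{th:reg}
For every $\delta>0$ there is $\eps=\eps(b,\delta)\in(0,1)$ with the following property. Suppose that $R\ge1/\eps$ and
\[
\Gamma(u)\le1\text{ on }B(x,R),\qquad \Gamma(u)(x)\ge1-\eps,\qquad [u]_{x,R}\le\eps.
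\]
Then there is a form $\alpha$ which, at every vertex of $B(x,\eps R)$, is parallel and satisfies $|\alpha|=1$ and $|\nabla u-\alpha|\le\delta$.
\end{theorem}

The form $\alpha$ is obtained by rounding the increments of $u$. The difficulty is to show that the rounding works at every vertex, and not only at most of them.

\subsection{Rounding the gradient}

Fix a sorted list $S_0$ with $|S_0|=1$ whose entries sum to zero. In this subsection constants may also depend on $S_0$.

Let $\mathcal A$ consist of $0$, the entries of $S_0$ and their negatives. Choose $\vartheta>0$ so that every non-zero sum of four elements of $\mathcal A$ exceeds $4\vartheta$ in absolute value. Given $u$, let $\alpha(z,z')$ be the element of $\mathcal A$ within $\vartheta$ of $\nabla u(z,z')$ if there is one, and $0$ otherwise. This defines a form. Put
\[
\zeta=|S_u-S_0|,\qquad\delta_0=\vartheta/\sqrt{2\cdot b!}\,.
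\]
If $\zeta(z)\le\delta_0$, then $S_u(z)$ rounds entrywise to $S_0$. Therefore
\begin{equation}\label{eq:round}
|\alpha|(z)=1,\qquad D_\alpha1(z)=0,\qquad|\nabla u-\alpha|(z)=\zeta(z).
\end{equation}
Moreover,
\begin{equation}\label{eq:par}
\zeta\le\delta_0\text{ on }B(z,1)\quad\Longrightarrow\quad\alpha\text{ is parallel at }z.
\end{equation}
Indeed, the sum of $\alpha$ around a cycle of length $3$ or $4$ through $z$ is at most $4\vartheta$ in absolute value, and so is zero. Hence $\alpha=\nabla f$ on the edges meeting $B(z,1)$, for some $f$. By \eqref{eq:round}, $\Delta f=0$ and $\Gamma(f)=1$ on $B(z,1)$, which gives $\Gamma_2(f)(z)=0$.

\begin{lemma}\label{lem:point}
Let $R$ be dyadic, let $\Gamma(u)\le1$ on $B(y,32R)$, and put
\[
\E=\avg_{B(y,32R)}\big(\zeta^2+R^2Q(u)\big)+[u]_{y,32R}.
\]
If $R$ is large enough and $\E$ is small enough, in terms of $b$ and $S_0$, then $\zeta(y)^2\lesssim\E$.
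\end{lemma}
\begin{proof}
All computations take place in $B(y,32R)$, and we assume $\E\le1$.

\emph{Step 1: an excess function.} Let $\chi_0:[0,\infty)\to[0,1]$ be a Lipschitz function equal to $1$ on $[0,\delta_0/2]$ and to $0$ on $[\delta_0,\infty)$. Define
\[
\chi(z)=\chi_0\Big(\max_{B(z,3)}\zeta\Big),\qquad \sigma(z)=\osc_{B(z,2)}\chi,\qquad\tilde\alpha(z,z')=\frac{\chi(z)+\chi(z')}2\,\alpha(z,z'),
\]
and
\[
w=\Gamma(\tilde\alpha,u),\qquad e=\Gamma(u)+1-2w.
\]
We claim that
\begin{equation}\label{eq:e}
\tfrac14\zeta(z)^2\le e(z)\lesssim\max_{B(z,4)}\zeta^2 .
\end{equation}
If $\zeta(z)\ge\delta_0$, then $w(z)=0$, so $e(z)\ge1\ge\zeta(z)^2/4$. Otherwise the lower bound follows from \eqref{eq:round} and the inequality $s^2+t^2-2\lambda st\ge\frac12(s-t)^2$, valid for $0\le\lambda\le1$. For the upper bound, note that $e$ is bounded, and that $e(z)=\zeta(z)^2$ if $\zeta\le\delta_0/2$ on $B(z,4)$.

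\emph{Step 2: the excess is almost subharmonic.} Let $\tilde D=D_{\tilde\alpha}$, $\beta=\tilde D1$ and $T=[\Delta,\tilde D]$. The operator $T$ is symmetric, has range two, and satisfies $T1=\Delta\beta$. If $\chi=0$ on $B(z,2)$, then $\beta(z)$ and row $z$ of $T$ vanish. If not, then $\alpha$ is parallel at $z$ by \eqref{eq:par}, and $\tilde\alpha=\chi(z)\alpha+O(\sigma(z))$ on the edges meeting $B(z,1)$. In both cases Lemma \ref{lem:commute} gives
\begin{equation}\label{eq:T}
|T(z,z')|+|\beta(z)|\lesssim\sigma(z).
\end{equation}

Let $\eta$ be finitely supported. Since $w=\tilde Du-\beta u$,
\[
\langle\Delta\eta,w\rangle=\langle\eta,Tu\rangle+\langle\eta,\tilde D\Delta u\rangle-\langle\beta u,\Delta\eta\rangle.
\]
By the symmetry of $T$,
\[
\langle\eta,Tu\rangle=\langle\Delta(\eta u),\beta\rangle-\frac12\sum_{z,z'}\mu(z)T(z,z')(\eta(z')-\eta(z))(u(z')-u(z)).
\]
When we expand $\Delta(\eta u)$, the terms containing $u\Delta\eta$ cancel, and we obtain
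\begin{align*}
\langle\Delta\eta,w\rangle={}&-\frac12\sum_{z,z'}\mu(z)T(z,z')(\eta(z')-\eta(z))(u(z')-u(z))\\
&+2\langle\beta,\Gamma(\eta,u)\rangle+\langle\eta,\Gamma(\tilde\alpha,\Delta u)+2\beta\Delta u\rangle.
\end{align*}
The point of this identity is that $T$ is paired only with differences of $\eta$.

Take $\eta$ from Lemma \ref{lem:test}(ii). We have $\langle\eta,1\rangle\lesssim R^2$, $|\Delta u|\le\E/R$ and $|\nabla\Delta u|\le\E/R^2$. So \eqref{eq:T} yields
\[
|\langle\Delta\eta,w\rangle|\lesssim\E+\sum_{r\le s\le R}s\avg_{B(y,2s)}\sigma .
\]
On the other hand,
\[
\langle\Delta\eta,\Gamma(u)+1\rangle=2\langle\eta,\Gamma_2(u)+\Gamma(u,\Delta u)\rangle\ge2\langle\eta,\Gamma_2(u)\rangle-C\E.
\]
Set
\[
a(s)=s^2\avg_{B(y,s)}Q(u),\qquad J(r)=\avg_{B(y,r)}\zeta^2+\sum_{r\le s\le32R}a(s).
\]
We combine the last two estimates with \eqref{eq:e} and the bounds on $\eta$ and $\Delta\eta$. The terms $(\Delta u)^2$ contribute $O(\E)$ to $J$, and so do the scales $s\geq R/4$, by doubling. Hence there is $C_0$ such that
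\begin{equation}\label{eq:J}
J(r)\le C_0\E+C\sum_{r\le s\le R}s\avg_{B(y,2s)}\sigma,\qquad 2\le r\le R/8,
\end{equation}
and $J(r)\le C_0\E$ for $R/4\le r\le32R$.

\emph{Step 3: the error is superlinear.} By Lemma \ref{lem:gap}, $\sigma(z)^2\lesssim\sum_{B(z,L+5)}Q(u)$. Also $\sigma(z)=0$ unless $\zeta>\delta_0/2$ somewhere in $B(z,5)$. Let $s\ge L+5$, and suppose that $\avg_{B(y,4s)}\zeta\le\delta_0/4$. By Chebyshev's inequality, Proposition \ref{pro:known}(b) and Lemma \ref{lem:gap}, the proportion of $B(y,4s)$ on which $\zeta>\delta_0/2$ is
\[
\lesssim\Big(s^2\avg_{B(y,8s)}\Gamma(\zeta)\Big)^\kappa\lesssim a(16s)^\kappa.
\]
The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:super}
s\avg_{B(y,2s)}\sigma\lesssim a(16s)^{(1+\kappa)/2}.
\end{equation}

We prove $J(r)\le2C_0\E$ for dyadic $r\ge L+5$ by downward induction. Suppose that this holds at all scales from $2r$ to $32R$. If $2C_0\E\le\delta_0^2/16$, then \eqref{eq:super} applies to every term of \eqref{eq:J}. Since $\kappa>1$,
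\[
J(r)\le C_0\E+C(2C_0\E)^{(1+\kappa)/2}\le2C_0\E
\]
when $\E$ is small. At the least dyadic $r\ge L+5$, this gives $\zeta(y)^2\lesssim\E$.
\end{proof}

\subsection{Proof of Theorem \ref{th:reg}}

Suppose that the theorem fails for some $\delta$, and take a sequence of counterexamples with $\eps\to0$. All limits below are along this sequence. Put $R'=\sqrt\eps R$, so that $R'\to\infty$.

On $B(x,R)$ the function $h=1-\Gamma(u)$ takes values in $[0,1]$ and satisfies $\Delta h\le2\eps/R^2$. Dynkin's formula and \eqref{eq:exit} give, for $t=R'^2$,
\[
P_t(h\one_{B(x,R)})(x)\le h(x)+2\eps+\mathbb P_x(\tau_{x,R/2}\le t)\longrightarrow0 .
\]
By Proposition \ref{pro:known}(c), $\avg_{B(x,R')}h\to0$. With the cutoff $\varphi$ of Lemma \ref{lem:test}(i) at scale $R'$, we have
\[
2\langle\varphi,\Gamma_2(u)\rangle=-\langle\Delta\varphi,h\rangle-2\langle\varphi,\Gamma(u,\Delta u)\rangle.
\]
It follows that $R'^2\avg_{B(x,R'/4)}Q(u)\to0$.

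By Lemma \ref{lem:gap} and the Poincar\'e inequality, the variance of $S_u$ on $B(x,R'/16)$ tends to zero. Along a subsequence, its mean converges to a sorted list $S_0$, so that
\[
\avg_{B(x,R'/16)}|S_u-S_0|^2\to0.
\]
We have $|S_0|=1$ because $|S_u|^2=1-h$. The entries of $S_0$ sum to zero because $|\Delta u|\le\eps/R$.

Now apply Lemma \ref{lem:point} with this fixed $S_0$ at each $y\in B(x,\eps R+1)$, using a dyadic radius between $2^{-11}R'$ and $2^{-10}R'$. By doubling, $\E\to0$ uniformly in $y$. Hence $\zeta\to0$ uniformly on $B(x,\eps R+1)$. By \eqref{eq:round} and \eqref{eq:par}, the rounded form $\alpha$ eventually satisfies the conclusion of the theorem. This is a contradiction. \qed

\section{Frames and decay of gradients}\label{sec:decay}

Let $\eps_0=\eps_0(b)\in(0,1)$ be a small constant, chosen just below.

\begin{definition}
A \emph{$k$-frame} on $B(x,R)$ consists of functions $u_1,\dots,u_k$ with $[u_j]_{x,R}\le1$, and forms $\alpha_1,\dots,\alpha_k$, such that at every vertex of the ball:
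\begin{enumerate}
\item[1)] each $\alpha_j$ is parallel, $|\alpha_j|\le2$ and $|\nabla u_j|\le2$;
\item[2)] writing $D_i=D_{\alpha_i}$, we have $|D_iu_i-1|\le\eps_0$ for all $i$, and $|D_iu_j|\le\eps_0$ for $i<j$.
\end{enumerate}
Let $\rho_k(x)\in[0,\infty]$ be the supremum of the radii $R$ for which $B(x,R)$ carries a $k$-frame, or $0$ if there is none. In particular $\rho_0\equiv\infty$.
\end{definition}

The matrix $(D_iu_j)$ is entrywise within $\eps_0$ of a triangular matrix with unit diagonal and entries bounded by $4$. We fix $\eps_0$ so that, for $k\le b+1$, all such matrices are invertible with uniformly bounded inverses. Then the gradients $\nabla u_j(x,\cdot)$ are linearly independent. Since $x$ has at most $b$ neighbors, there is no $(b+1)$-frame, and $\rho_{b+1}\equiv0$.

A frame restricts to a frame on any smaller ball. Hence each $\rho_k$ is either $1$-Lipschitz or identically infinite.

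Put
\[
W_{x,s}(v)=\sup_{B(x,s)}|\nabla v|+[v]_{x,s}.
\]
The next result says that, as long as no new parallel direction appears, the part of a gradient orthogonal to the frame decays.

\begin{proposition}\label{pro:decay}
There is $\gamma=\gamma(b)\in(0,1]$ with the following property. Suppose that $B(x,r)$ carries a $k$-frame, and that $D_iv(x)=0$ for $i=1,\dots,k$. Then
\[
W_{x,s}(v)\le2(s/r)^\gamma\,W_{x,r}(v)\qquad\text{whenever }\max\{1,\rho_{k+1}(x)\}\le s\le r.
\]
\end{proposition}
\begin{proof}
Let $\eps$ be given by Theorem \ref{th:reg} with $\delta=\eps_0$. Choose $n$ with $(1-\eps)^n<1/16$. Let $\lambda\le\eps/6$ be a small constant, to be fixed below, and put $\theta=\lambda^{n+1}$. By iteration, with $\theta^\gamma=1/2$, it suffices to prove
\[
W_{x,\theta s}(v)\le\tfrac12W_{x,s}(v)\qquad\text{when }s\le r\text{ and }\theta s\ge\max\{1,\rho_{k+1}(x)\}.
\]
Suppose that this fails, and normalize so that $W_{x,s}(v)=1$. Let $s_j=\lambda^js$ and $t_j=\sup_{B(x,s_j)}\Gamma(v)$. Since $[v]_{x,s_j}\le\lambda^j$, we have $1\ge t_1\ge\dots\ge t_{n+1}\ge1/16$. So $t_{j+1}\ge(1-\eps)t_j$ for some $1\le j\le n$.

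Put $u=v/\sqrt{t_j}$. On $B(x,s_j)$ we have $\Gamma(u)\le1$, and $[u]_{x,s_j}\le4\lambda\le\eps$. There is $x'\in B(x,s_{j+1})$ with $\Gamma(u)(x')\ge1-\eps$. Also $s_j/2\ge1/(2\lambda)\ge1/\eps$. Theorem \ref{th:reg} therefore applies on $B(x',s_j/2)$. It gives a form $\alpha$ which is parallel on $B(x',\eps s_j/2)\supset B(x,2s_{j+1})$, with $|\alpha|=1$ and $|D_\alpha u-1|\le\eps_0$ there.

For $i\le k$, the function $D_iu$ vanishes at $x$. On $B(x,s_j)$ it satisfies $|D_iu|\le2$ and, by Lemma \ref{lem:commute}, $|\Delta D_iu|=|D_i\Delta u|\le2s_j^{-2}$. By Lemma \ref{lem:osc}, $|D_iu|\lesssim\lambda^{1/2}$ on $B(x,2s_{j+1})$. We fix $\lambda$ so that this bound is at most $\eps_0$.

Adjoining $u_{k+1}=u$ and $\alpha_{k+1}=\alpha$ now produces a $(k+1)$-frame on $B(x,2s_{j+1})$. Thus $\rho_{k+1}(x)\ge2\theta s$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gap}]
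The function $\Gamma(u)$ is subharmonic. Testing it against $\eta$ from Lemma \ref{lem:test}(ii), with $r=2$, gives $\Gamma(u)(y)\lesssim\avg_{B(y,R)}\Gamma(u)$. The identity $2\langle\varphi,\Gamma(u)\rangle=\langle\Delta\varphi,u^2\rangle$ bounds this average by $CR^{-2}\sup_{B(y,4R)}u^2$. Hence $W_{o,R}(u)=o(R^\gamma)$.

Let $k$ be the largest index with $\rho_k\equiv\infty$. For each $R$, take a $k$-frame on $B(o,R)$, and choose $v=u-\sum_jc_ju_j$ with $D_iv(o)=0$ for all $i$. Then $|c_j|\lesssim|\nabla u|(o)$, so $W_{o,R}(v)=o(R^\gamma)$. Fix $s\ge\max\{1,\rho_{k+1}(o)\}$, apply Proposition \ref{pro:decay}, and let $R\to\infty$. We obtain $\sup_{B(o,s)}|\nabla u|\lesssim|\nabla u|(o)$. Thus $\nabla u$ is bounded.

If $u$ is not constant, normalize so that $\sup\Gamma(u)=1$. Given $\delta$, apply Theorem \ref{th:reg} at a point where $\Gamma(u)\ge1-\eps$, and let $R\to\infty$. This gives $|\nabla u|\ge1-\delta$ everywhere, and $\delta$ was arbitrary.
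\end{proof}

\section{Bi-Lipschitz embedding}\label{sec:embed}

We first build maps that separate points at one scale $r$, and whose increments are summable over $r$. We then add up the scales.

\subsection{A smoothing operator of finite range}

The spectrum of $-\Delta$ lies in $[0,2b]$. For a positive integer $r$, define
\[
H(\lambda)=\Big(\frac{\sin r\theta}{r\sin\theta}\Big)^{2n_0},\qquad\lambda=2b\sin^2\theta,
\]
where $n_0=n_0(b)$ is large. This is a polynomial in $\lambda$ of degree less than $n_0r$, with $H(0)=1$ and $0\le H(\lambda)\lesssim(1+r^2\lambda)^{-n_0}$ on $[0,2b]$. We also write $H$ for the operator $H(-\Delta)$, and set
\[
\xi_x=H\delta_x,\qquad \nu(x)=V(x,r)^{-1/2}.
\]

\begin{lemma}\label{lem:xi}
The function $\xi_x$ is supported in $B(x,n_0r)$, and $\|\xi_x\|\gtrsim\nu(x)$. For $j=0,1$ and $y\sim x$,
\[
\|\Delta^j\xi_x\|\lesssim r^{-2j}\nu(x),\qquad\|\Delta^j(\xi_y-\xi_x)\|\lesssim r^{-2j-1}\nu(x).
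\]
Consequently, if $\|h\|\le1$, then $W_{x,r}(Hh)\lesssim\nu(x)/r$.
\end{lemma}
\begin{proof}
The support is clear from the degree of $H$. The lower bound follows from $\langle\xi_x,1\rangle=1$, the Cauchy--Schwarz inequality and doubling.

With $a=2n_0-2j$, the function $(1+r^2\lambda)^{-a}$ is a constant multiple of $\int_0^\infty s^{a-1}e^{-s}e^{-sr^2\lambda}\,ds$. By the spectral theorem,
\[
\|\Delta^jHf\|^2\lesssim r^{-4j}\int_0^\infty s^{a-1}e^{-s}\|P_{sr^2/2}f\|^2\,ds.
\]
For all $t>0$ we have $\sup_zp_t(x,z)\lesssim V(x,\sqrt t)^{-1}$. Hence $\|P_t\delta_x\|^2\lesssim V(x,\sqrt t)^{-1}$. By duality and Proposition \ref{pro:known}(e), also $\|P_t(\delta_y-\delta_x)\|^2\lesssim t^{-1}V(x,\sqrt t)^{-1}$. By doubling, $V(x,r)/V(x,r\sqrt{s/2})\lesssim1+s^{-C}$, so the integrals converge once $n_0$ is large. This proves the two upper bounds.

The last assertion follows from them, because $\Delta^jHh(y)=\langle h,\Delta^j\xi_y\rangle$.
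\end{proof}

\subsection{Separation at one scale}

For a frame on $B(z,R)$, write $u=(u_1,\dots,u_k)$. For a dyadic scale $r\le R$, put
\begin{equation}\label{eq:m}
m=m(r)=\min\{r,R/r\}^{1/4},\qquad\ell=\ell(r)=mr.
\end{equation}

\begin{lemma}\label{lem:scale}
There are positive constants $K,A_0,N_0,\eta_0$ with the following property. Given a $k$-frame on $B(z,R)$, a dyadic $r\in[A_0,R/A_0]$ and a vertex $z'\in B(z,R/4)$, there is a map $\Psi:B(z',3\ell)\to[0,1]^{N_0}$ such that:
\begin{enumerate}
\item[(i)] if $x\sim y$, then
\[
|\Psi(x)-\Psi(y)|\lesssim\frac1r\Big(\min\big\{1,(\rho_{k+1}(x)/r)^\gamma\big\}+m^{-\gamma}\Big);
\]
\item[(ii)] if $x,y\in B(z',\ell)$, $Kr\le d(x,y)\le2Kr$ and $|u(x)-u(y)|\le\eta_0d(x,y)$, then $|\Psi(x)-\Psi(y)|\ge1/16$.
\end{enumerate}
\end{lemma}
\begin{proof}
Taking $A_0$ large makes $m$ as large as we wish. Note that $1/r\le m^{-4}$ and $\ell/R\le m^{-3}$. If $k=0$, all the sums over the frame below are empty.

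Let $F=(F_1,\dots,F_k)$ be the linear transform of $u-u(z')$ for which $D_iF_j(z')=\delta_{ij}$. Its coefficients are bounded. Set $\alpha_i=0$ on the edges that do not meet $B(z,R)$, so that the $D_i$ become skew-adjoint operators on $\ell^2$ of norm $O(1)$. Choose an integer $T$ comparable to $\ell$, so large that $b\,|\sum_iF_i(x)\alpha_i|\le T$ on all edges, for all $x\in B(z',3\ell)$. We work in
\[
\Omega=B(z',T+4\ell)\subset B(z,R/3).
\]
On $\Omega$ we have $|F|\lesssim\ell$. Lemma \ref{lem:osc}, applied to $D_iF_j$ on $B(z',R/2)$, gives
\begin{equation}\label{eq:DF}
D_iF_j=\delta_{ij}+O(m^{-3/2})\qquad\text{on }\Omega.
\end{equation}

\emph{Step 1: a map into Hilbert space.} For $\tau\in\R^k$, let $U_\tau=\exp(\tau\cdot D)$, a unitary operator. Define
\[
\Phi(x)=U_{F(x)}\xi_x,\qquad\hat\Phi(x)=\Phi(x)/\|\xi_x\|,\qquad x\in\Omega.
\]
The factor $U_{F(x)}$ will cancel the variation of $\xi_x$ in the parallel directions.

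The commutators $[\Delta,D_i]$ and $[D_i,D_j]$ are symmetric or skew-symmetric. By Lemma \ref{lem:commute}, they therefore annihilate functions supported in $B(z,R-1)$. Let $\xi$ be supported in $B(z,R/2)$, as all the $\xi_x$ with $x\in\Omega$ are. Then any product of at most $R/4$ of the operators $\Delta,D_i$ acts on $\xi$ independently of the order of its factors. Comparing power series, whose terms of degree at most $R/4$ agree, we get
\begin{equation}\label{eq:group}
\|U_\tau U_{\tau'}\xi-U_{\tau+\tau'}\xi\|\lesssim e^{-cR}\|\xi\|\qquad\text{for }|\tau|,|\tau'|\lesssim\ell.
\end{equation}
For $g$ supported in $B(z,R-2)$, we have $D_ig=\Gamma(\alpha_i,g)$, so $\|D_ig\|^2\lesssim\langle g,-\Delta g\rangle$. Hence
\[
\|D_iD_j\xi\|^2\lesssim\langle D_j\xi,-\Delta D_j\xi\rangle=\langle D_j^2\xi,\Delta\xi\rangle.
\]
Taking first $i=j$, we conclude that $\|D_iD_j\xi\|\lesssim\|\Delta\xi\|$ for all $i,j$.

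Let $x\sim y$ lie in $\Omega$, and let $\tau=F(y)-F(x)=O(1)$. By the last two estimates and Lemma \ref{lem:xi}, both $\|(\tau\cdot D)^2\xi_y\|$ and $\|\tau\cdot D(\xi_y-\xi_x)\|$ are $O(\nu(x)/r^2)$. So \eqref{eq:group} and Taylor's formula give
\[
\Phi(y)-\Phi(x)=U_{F(x)}a_{xy}+O(\nu(x)/r^2),\qquad a_{xy}=\xi_y-\xi_x+\tau\cdot D\xi_x .
\]
Here $\|a_{xy}\|\lesssim\nu(x)/r$. After normalizing, we obtain
\begin{equation}\label{eq:lin}
\hat\Phi(y)-\hat\Phi(x)=L_xa_{xy}+O(r^{-2}).
\end{equation}
The linear map $L_x$ is $\|\xi_x\|^{-1}U_{F(x)}$ followed by the projection orthogonal to $\hat\Phi(x)$. It does not depend on $y$, and its norm is $O(1/\nu(x))$.

To estimate $a_{xy}$, let $\|h\|\le1$ and $g=Hh$. Since $D_i\xi_x=HD_i\delta_x$, we have $\langle h,D_i\xi_x\rangle=-D_ig(x)$. Therefore
\[
\langle h,a_{xy}\rangle=\nabla(g-\mathbf c\cdot F)(x,y),\qquad\text{where }\mathbf c=(D_ig(x))_i=O(\nu(x)/r).
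\]
By \eqref{eq:DF}, there is $\mathbf c'=\mathbf c+O(m^{-3/2}\nu(x)/r)$ such that $v=g-\mathbf c'\cdot F$ satisfies $D_iv(x)=0$ for all $i$. By Lemma \ref{lem:xi}, $W_{x,r}(v)\lesssim\nu(x)/r$. We apply Proposition \ref{pro:decay} with $s=\max\{1,\rho_{k+1}(x)\}$ when this is at most $r$, and take the supremum over $h$. With \eqref{eq:lin}, this gives
\begin{equation}\label{eq:lip}
\|\hat\Phi(y)-\hat\Phi(x)\|\lesssim\frac1r\Big(\min\big\{1,(\rho_{k+1}(x)/r)^\gamma\big\}+m^{-\gamma}\Big).
\end{equation}
We also have
\[
\Delta(g-\mathbf c\cdot F)(x)=O(\nu(x)/r^2),\qquad D_i(g-\mathbf c\cdot F)(x)=O(m^{-3/2}\nu(x)/r).
\]
Summing \eqref{eq:lin} over $y$ with the weights $q(x,y)$ and $q(x,y)\alpha_i(x,y)$, we get
\begin{equation}\label{eq:drift}
\|\Delta\hat\Phi(x)\|+\|D_i\hat\Phi(x)\|\lesssim m^{-3/2}/r
\end{equation}
whenever $B(x,1)\subset\Omega$. In \eqref{eq:drift} the operators act on the variable $x$.

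\emph{Step 2: separation.} Put $K=4n_0$. We claim that there is a constant $\eta_1>0$ such that, for $x,y\in\Omega$,
\begin{equation}\label{eq:sep}
d(x,y)\ge Kr,\quad|F(x)-F(y)|\le\eta_1d(x,y)\quad\Longrightarrow\quad\|\hat\Phi(x)-\hat\Phi(y)\|\ge1 .
\end{equation}
Let $s=d(x,y)$ and $\tau=F(y)-F(x)$. The supports of $\xi_x$ and $\xi_y$ are at distance at least $s/2$, so $\langle\xi_x,(\tau\cdot D)^j\xi_y\rangle=0$ for $j<s/2$. By \eqref{eq:group},
\[
|\langle\hat\Phi(x),\hat\Phi(y)\rangle|\le Ce^{-cR}+\sum_{j\ge s/2}\frac{(C\eta_1s)^j}{j!}\le\frac12
\]
if $\eta_1$ is small. This proves the claim.

\emph{Step 3: moving into a slab.} We claim that for every $x\in B(z',3\ell)$ there is $x'\in B(x,T)$ with
\begin{equation}\label{eq:slab}
|F(x')|/r+\|\hat\Phi(x')-\hat\Phi(x)\|\lesssim m^{-1/2}.
\end{equation}
Let $\lambda=-bF(x)/T\in\R^k$. Run a discrete time chain $(Y_j)$ from $x$, which jumps from $y$ to a neighbor $y'$ with probability
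\[
\frac1{2b}\,q(y,y')\big(1+\lambda\cdot\alpha(y,y')\big),
\]
and otherwise stays at $y$. These are valid probabilities by the choice of $T$. The mean increment of a function $f$ in one step is $(\Delta f+2\lambda\cdot Df)/(2b)$.

By \eqref{eq:DF} and $|\Delta F|\lesssim1/R$, the mean increments of $F/r$ are $-F(x)/(rT)+O(m^{-3/2}/r)$. By \eqref{eq:drift}, those of $\hat\Phi$ are $O(m^{-3/2}/r)$. All the increments of both functions are $O(1/r)$. By orthogonality of martingale differences,
\[
\mathbb E\Big(|F(Y_T)|/r+\|\hat\Phi(Y_T)-\hat\Phi(x)\|\Big)\lesssim\frac{\sqrt T}r+\frac{Tm^{-3/2}}r\lesssim m^{-1/2}.
\]
So some value of $Y_T$ satisfies \eqref{eq:slab}.

\emph{Step 4: reduction to finite dimension.} Let $\mathcal N$ be a maximal $\frac1{16}$-separated subset of $\hat\Phi(B(z',3\ell))$. Join two points of $\mathcal N$ if their distance is at most $1/3$. We claim that this auxiliary graph has bounded degree.

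By \eqref{eq:slab}, each $p\in\mathcal N$ is within $1/64$ of some $\hat\Phi(x_p)$ with $|F(x_p)|\le r$. If $p\ne p'$ are neighbors of the same point, then
\[
1/32\le\|\hat\Phi(x_p)-\hat\Phi(x_{p'})\|<1.
\]
The upper bound and \eqref{eq:sep} give $d(x_p,x_{p'})\lesssim r$. The lower bound and \eqref{eq:lip} then give $d(x_p,x_{p'})\gtrsim r$. By doubling, the number of such points is bounded.

Let $x,y\in B(z',\ell)$ with $d(x,y)\le2Kr$. By \eqref{eq:lip}, a geodesic from $x$ to $y$ can be cut into boundedly many pieces, along each of which $\hat\Phi$ moves by at most $1/16$. So there is a constant $n_1$ such that any points of $\mathcal N$ within $1/8$ of $\hat\Phi(x)$ and of $\hat\Phi(y)$ are at most $n_1$ steps apart in the auxiliary graph. Color $\mathcal N$ with a bounded number $N_0$ of colors, so that distinct points at most $n_1$ steps apart have different colors. Define
\[
\Psi_i(x)=\sum_{p\in\mathcal N\text{ of color }i}\Big(\frac18-\|\hat\Phi(x)-p\|\Big)_+,\qquad 1\le i\le N_0.
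\]
The summands have disjoint supports in $\ell^2$, so (i) follows from \eqref{eq:lip}.

For (ii), choose $\eta_0$ so that $|u(x)-u(y)|\le\eta_0d(x,y)$ implies $|F(x)-F(y)|\le\eta_1d(x,y)$. Let $p\in\mathcal N$ be within $1/16$ of $\hat\Phi(x)$, and let $i$ be its color. Then $\Psi_i(x)\ge1/16$. The only point of color $i$ that could be within $1/8$ of $\hat\Phi(y)$ is $p$, and \eqref{eq:sep} excludes it. Hence $\Psi_i(y)=0$.
\end{proof}

\subsection{Summation over scales}

\begin{proposition}\label{pro:local}
There are constants $A\ge8$ and $N_1$ with the following property. For every $k$-frame on a ball $B(z,R)$ with $R\ge A$, there is an $O(1)$-Lipschitz map $\Theta_z:V\to\R^{N_1}$, vanishing outside $B(z,R/2)$, such that $|\Theta_z(x)-\Theta_z(y)|\gtrsim d(x,y)$ whenever
\[
x\in B(z,R/8),\qquad A\le d(x,y)\le R/A,\qquad\rho_{k+1}(x)\le4A\,d(x,y).
\]
\end{proposition}
\begin{proof}
We use a constant $A_1\ge A_0$ and an integer $J$, which will be chosen in this order. Put $A=2KA_1$ and $A_2=2K(4A+1)$. Let $\theta:[0,\infty]\to[0,1]$ equal $1$ on $[0,1]$ and $0$ on $[2,\infty]$, and be linear in between.

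The first block of coordinates of $\Theta_z$ is
\[
\theta\big(4d(x,z)/R\big)\,\big(u(x)-u(z)\big).
\]
It is $O(1)$-Lipschitz, and it separates the pairs in the statement for which $|u(x)-u(y)|>\eta_0d(x,y)$.

For each dyadic $r\in[A_1,R/A_1]$, take $m$ and $\ell$ as in \eqref{eq:m}, and choose a maximal $\ell/2$-separated subset of $B(z,R/4)$. By doubling, we can color its points $z'$ with boundedly many colors so that the balls $B(z',4\ell)$ of one color are disjoint. Let $\Psi_{r,z'}$ be given by Lemma \ref{lem:scale}. For each color $i$, put
\[
f_{r,i}(x)=r\,\theta\Big(\frac{\rho_{k+1}(x)}{A_2r}\Big)\sum_{z'\text{ of color }i}\theta\Big(\frac{d(x,z')}{\ell}\Big)\Psi_{r,z'}(x).
\]
This map vanishes outside $B(z,R/2)$, and $|f_{r,i}|\lesssim r$. For $x\sim y$ and $\rho=\rho_{k+1}(x)$, Lemma \ref{lem:scale}(i) gives
\begin{equation}\label{eq:f}
|f_{r,i}(x)-f_{r,i}(y)|\le C\Big(m(r)^{-\gamma}+\one_{\{A_2r/2\le\rho\le3A_2r\}}+\one_{\{\rho\le3A_2r\}}(\rho/r)^\gamma\Big).
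\end{equation}
The constant $C$ does not depend on $A_1$ or $A_2$. Moreover
\begin{equation}\label{eq:summ}
\sum_{A_1\le r\le R/A_1}m(r)^{-\gamma}\lesssim A_1^{-\gamma/4}.
\end{equation}

The remaining blocks of $\Theta_z$ are the maps
\[
\sum_{\log_2r\equiv j\ (\mathrm{mod}\ J)}f_{r,i},
\]
one for each color $i$ and each residue $j$. The right side of \eqref{eq:f} has a sum over $r$ that is bounded in terms of $b$ and $A_2$. So these blocks are Lipschitz.

Now let $x,y$ be as in the statement, with $|u(x)-u(y)|\le\eta_0d(x,y)$. Choose a dyadic $r$ with $Kr\le d(x,y)<2Kr$. Then $r\in[A_1,R/A_1]$, and $\rho_{k+1}\le A_2r$ along a geodesic from $x$ to $y$. Some net point $z'$ at scale $r$ is within $\ell/2$ of $x$, and for large $A_1$ it is within $\ell$ of $y$. If $i$ is its color, Lemma \ref{lem:scale}(ii) gives
\[
|f_{r,i}(x)-f_{r,i}(y)|\ge r/16.
\]
We bound the other terms $f_{r',i}$ in the same block. Those with $r'\le2^{-J}r$ contribute $O(2^{-J}r)$ to the difference. For those with $r'\ge2^Jr$, we sum \eqref{eq:f} along the geodesic. The middle term vanishes if $J\geq2$, so by \eqref{eq:summ} they contribute at most
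\[
CKr\big(A_1^{-\gamma/4}+(A_22^{-J})^\gamma\big).
\]
Choose first $A_1$, which fixes $A$ and $A_2$, and then $J$, so that all these contributions total at most $r/32$. Then $|\Theta_z(x)-\Theta_z(y)|\ge r/32\gtrsim d(x,y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix a large number $\Lambda$, and put $\rho_k^\Lambda=\min\{\rho_k,\Lambda\}$. For $0\le k\le b$ and dyadic $R\ge A$, let $Z_{k,R}$ be a maximal $R/8$-separated subset of $\{2R\le\rho_k^\Lambda<4R\}$. Each $z\in Z_{k,R}$ has a $k$-frame on $B(z,R)$, and hence a map $\Theta_z$ from Proposition \ref{pro:local}.

On $B(z,R)$ we have $R\le\rho_k^\Lambda\le5R$. For fixed $k$, two such balls that meet therefore have comparable radii, and by doubling each ball meets boundedly many others. Color them with boundedly many colors, so that balls of one color are disjoint. For each $k$ and each color, the sum of the corresponding maps $\Theta_z$ is $O(1)$-Lipschitz. We take these sums as blocks of a map $\Theta^\Lambda$.

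We add one more block. Color $V$ with boundedly many colors, so that distinct vertices at distance less than $A$ have different colors, and send each vertex to the unit vector of its color. This block is Lipschitz, and it separates all pairs at distance less than $A$.

Suppose that $s=d(x,y)$ satisfies $A\le s\le\Lambda/(4A)$. Since $\rho_0^\Lambda=\Lambda$ and $\rho_{b+1}=0$, there is $k\le b$ with
\[
\rho_k^\Lambda(x)\ge4As>\rho_{k+1}(x).
\]
Choose a dyadic $R$ with $2R\le\rho_k^\Lambda(x)<4R$. Then $R>As$, and some $z\in Z_{k,R}$ is within $R/8$ of $x$. The block containing $\Theta_z$ coincides with $\Theta_z$ at $x$ and at $y$. By Proposition \ref{pro:local}, $|\Theta^\Lambda(x)-\Theta^\Lambda(y)|\gtrsim s$.

The dimension of the target and all the constants are independent of $\Lambda$. Translate the maps $\Theta^\Lambda$ so that they vanish at a fixed vertex, and let $\Lambda\to\infty$ along a pointwise convergent subsequence. The limit is a map $V\to\R^N$ whose increments are comparable to $d(x,y)$ for all pairs. Multiplying it by a large constant and rounding to the nearest point of $\Z^N$ gives the map $\Theta$.
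\end{proof}

\end{document}
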